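\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Std}{\operatorname{Std}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\HT}{\operatorname{HT}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\mc}[1]{\mathcal{#1}}
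\newcommand{\mf}[1]{\mathfrak{#1}}

\title[Extremal weights and irreducibility]{Extremal weights and irreducibility of polarized automorphic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feng and Whitmore proved that the Galois representations of a polarized, regular algebraic, cuspidal automorphic representation of $\GL_n$ over a totally real or CM field are irreducible above a density one set of primes, provided that $7\nmid n$ and that $n$ is either not a multiple of $4$ or is four times a prime. We give a short proof, valid whenever $7\nmid n$ and $16\nmid n$. It follows one vertex of the weight polytope through the compatible system, and it does not factor any Galois representation as a tensor product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview and main result}

In the Langlands correspondence, cuspidal automorphic representations are expected to match irreducible Galois representations. We study this expectation for a polarized, regular algebraic, cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb{A}_F)$, where $F$ is totally real or imaginary CM. Such a $\pi$ has a compatible system $(\rho_\lambda)_\lambda$ of $n$-dimensional representations of $G_F$ \cite[Theorem 2.1.1]{BLGGT14}. One asks for a large set $\mc{L}$ of rational primes above which all the $\rho_\lambda$ are irreducible. Table \ref{table} lists some of the known answers.

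\begin{table}[htbp]
\centering
\begin{tabular}{c|c|c|c}
$n$ & Further hypothesis & $\mc{L}$ & Reference\\ \hline
all & extremely regular weight & density $1$ & \cite{BLGGT14}\\
all & & positive density & \cite{PT15}\\
$\leq 6$ & & density $1$ & \cite{Xia19}\\
$\leq 6$ & & cofinite & \cite{Hui23}\\
$4\nmid n$ or $n=4p$ & $7\nmid n$ & density $1$ & \cite{FW25}\\
$4\nmid n$ or $n=4p$ & & density $1$ & \cite{Dai26}\\
$8$ & $F=\Q$ & cofinite & \cite{Lee26}
\end{tabular}
\caption{Earlier irreducibility theorems ($p$ denotes a prime)}
\label{table}
\end{table}

The proof of Feng and Whitmore \cite{FW25} writes one member of the system as a tensor product of Galois representations with simple derived monodromy. It shows that the factors descend to a CM field and are crystalline, polarized and odd, so that they lie in compatible systems of their own. It then treats each simple Lie algebra in turn. Dai's extension \cite{Dai26} builds on that proof.

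We give a direct argument for the following theorem. It contains \cite[Theorem 1.1]{FW25}, because $16$ never divides $4p$.

\begin{theorem}\label{thm:main}
Assume that $7\nmid n$ and $16\nmid n$. Let $(\rho_\lambda)_\lambda$ be the compatible system of a polarized, regular algebraic, cuspidal automorphic representation of $\GL_n(\mathbb{A}_F)$, with $F$ totally real or imaginary CM. Then $\rho_\lambda$ is irreducible for all $\lambda$ above a set of rational primes of Dirichlet density $1$.
\end{theorem}

As in \cite{FW25}, intersecting this set with the one given by \cite[Proposition 5.3.2]{BLGGT14} yields a residual statement.

\begin{corollary}
In the situation of Theorem \ref{thm:main}, $\overline{\rho}_\lambda|_{G_{F(\zeta_\ell)}}$ is irreducible for all $\lambda\mid\ell$ and all $\ell$ in a set of Dirichlet density $1$.
\end{corollary}

\subsection{Summary of our methods}

Section \ref{sec:reduction} reduces the theorem to the case in which some member $\rho_{\lambda_0}$ is strongly irreducible. The weights of the derived monodromy group do not depend on $\lambda$; let $P$ be their convex hull. There are then three steps.

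First, it suffices to find \emph{one} polarized summand of $\rho_\lambda$ having a vertex of $P$ among its weights. Such a summand lies in a compatible system. At $\lambda_0$ this system contains the highest weight of $\rho_{\lambda_0}$, so it has rank $n$ (Proposition \ref{prop:vertex}).

Second, we find such a summand. The polarization induces an involution $\theta$ of $P$. By transporting the sum of the positive coroots from $\lambda_0$ to $\lambda$, we see that $\theta$ exchanges the unique highest and lowest points of $P$ in some direction (Proposition \ref{prop:theta}). Since $P$ is a product of very simple polytopes, this forces $\theta$ to preserve a Weyl orbit of vertices, with one exception (Proposition \ref{prop:orbit}). At this point the theorem is proved for $8\nmid n$, which covers every dimension in \cite{FW25} other than $n=8$.

Third, in the exceptional case certain numbers attached to Frobenius elements are all squares in $\Q_\ell$. Section \ref{sec:exceptional} shows that this confines $\ell$ to a set of density zero.

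The automorphic input is limited to Theorems \ref{thm:aut} and \ref{thm:extend}, and potential automorphy is applied only to subrepresentations. We need no geometric or crystalline lifting theorems, no oddness criteria, no big image theorem in type $A$, and no theory of equal rank subalgebras. All of these are used in \cite{FW25}.

\subsection{Relation to earlier arguments}

The reduction in Section \ref{sec:reduction} is due to Xia \cite{Xia19} and rests on an idea of Patrikis and Taylor \cite{PT15}; we include a short proof. The comparison of complex conjugations at different $\lambda$ also comes from Xia \cite[Proposition 17]{Xia19}. Feng and Whitmore \cite[\S5]{FW25} carry a polarized summand back to $\lambda_0$ when the Lie algebra is simple and $0$ is not a weight, and the parity argument for $\mf{e}_6$ is theirs. Our analysis of $P$ is close in spirit to the study of formal characters in \cite{LP90,HY26}; the latter paper also recalls Hui and Lee's classification of rectangular representations, which is related to Lemma \ref{lem:cube}. Section \ref{sec:exceptional} adapts the method of Larsen and Pink \cite[\S8]{LP92}. Dai \cite{Dai26} used that method, also with quadratic extensions, for the group $G_2$.

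Lee \cite[\S1]{Lee26} reports an announcement by OpenAI that, for pure and integral compatible systems, the isomorphism class of the connected monodromy group is independent of $\lambda$. We have not examined that work and do not use it.

\subsection{Limitations}

The hypothesis on $n$ serves only to restrict the shape of $P$. Without it there are further ways for $\theta$ to move every Weyl orbit of vertices, arising for example from $\mf{sl}_3\subset\mf{g}_2$, $\mf{sl}_8\subset\mf{e}_7$ and $\mf{so}_{10}\subset\mf{so}_{11}$. In particular, we do not recover the cases with $7\mid n$ proved in \cite{Dai26}.

\subsection{Notation}

Number fields lie in a fixed $\Qbar$, and $G_K=\Gal(\Qbar/K)$. We index compatible systems by embeddings $\lambda:\Qbar\hookrightarrow\Qlbar$, and write $\lambda\mid\ell$. Representations have coefficients in $\Qlbar$. Frobenius elements are geometric, $q_v$ is the norm of $v$, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$.

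For $\sigma\in\Gal(\Qlbar/\Q_\ell)$, we obtain ${}^\sigma\rho$ by applying $\sigma$ to the matrix entries of $\rho$. If a complex conjugation $c$ preserves $K$, we put $\rho^c(g)=\rho(cgc)$. For $j:K\hookrightarrow\Qlbar$ one has
\begin{equation}\label{eq:HT}
\HT_{\sigma j}({}^\sigma\rho)=\HT_j(\rho),\qquad \HT_j(\rho^c)=\HT_{jc}(\rho).
\end{equation}
The \emph{monodromy group} of $\rho$ is the Zariski closure of its image. We call $\rho$ \emph{strongly irreducible} if the identity component of this group acts irreducibly.

\section{Preliminaries}

\subsection{Polarized compatible systems}

A \emph{compatible system} over $K$ means a weakly compatible system of semisimple representations, as in \cite[\S5.1]{BLGGT14}. Thus there are a number field $M$, which we take Galois over $\Q$, and polynomials $Q_v\in M[X]$ for all but finitely many $v$, such that $\rho_\lambda$ is unramified at each such $v\nmid\ell$ and $\rho_\lambda(\Frob_v)$ has characteristic polynomial $\lambda(Q_v)$. Each $\rho_\lambda$ is de Rham above $\ell$, and crystalline there if $\ell$ is large. Its Hodge--Tate weights do not depend on $\lambda$.

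The system is \emph{regular} if no $\HT_j(\rho_\lambda)$ has a repeated element. In that case the restriction of $\rho_\lambda$ to any open subgroup is multiplicity-free. The system is \emph{pure} of weight $w$ if $\alpha\cdot c(\alpha)=q_v^w$ for all roots $\alpha$ of $Q_v$ and all complex conjugations $c$.

Let $F$ be imaginary CM, with maximal totally real subfield $F^+$. Let $\rho$ be a representation of $G_F$ and $\mu$ a character of $G_{F^+}$. The pair $(\rho,\mu)$ is \emph{polarized and totally odd} if, for each complex conjugation $c$, we have $\mu(c)=-1$ and there is a non-degenerate symmetric pairing with
\begin{equation}\label{eq:pairing}
\langle\rho(g)x,\rho(cgc)y\rangle=\mu(g)\langle x,y\rangle\qquad(g\in G_F).
\end{equation}

\begin{definition}
A compatible system $(\rho_\lambda)_\lambda$ over an imaginary CM field $F$ is \emph{admissible} if it is regular and pure, and there is a compatible system of characters $(\mu_\lambda)_\lambda$ over $F^+$ such that every $(\rho_\lambda,\mu_\lambda)$ is polarized and totally odd. A subrepresentation $U\subset\rho_\lambda$ is then called \emph{polarized} if $U^c\cong U^\vee\otimes\mu_\lambda$.
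\end{definition}

The last condition does not depend on $c$. Admissibility is preserved by restriction to a CM extension.

\begin{lemma}\label{lem:odd}
If $U\subset\rho_\lambda$ is polarized, then $(U,\mu_\lambda)$ is polarized and totally odd.
\end{lemma}
\begin{proof}
The pairing \eqref{eq:pairing} is an isomorphism $\rho_\lambda^c\cong\rho_\lambda^\vee\otimes\mu_\lambda$ of multiplicity-free representations. It must therefore carry the summand $U^c$ onto the summand $U^\vee\otimes\mu_\lambda$. So its restriction to $U$ is non-degenerate, and it is still symmetric.
\end{proof}

\subsection{Automorphy results}

\begin{theorem}[{\cite[Theorem 2.1.1, \S5.1]{BLGGT14}, \cite[Theorem D]{PT15}}]\label{thm:aut}
Let $(\rho_\lambda)_\lambda$ be the compatible system of a polarized, regular algebraic, cuspidal automorphic representation over a totally real or imaginary CM field $F$. Its restriction to any imaginary CM field containing $F$ is admissible. At least one $\rho_\lambda$ is an irreducible representation of $G_F$.
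\end{theorem}

\begin{theorem}[\cite{BLGGT14}]\label{thm:extend}
Let $(\rho_\lambda)_\lambda$ be admissible over $F$. There is a set $\mc{L}_F$ of primes of Dirichlet density $1$ such that, for $\lambda\mid\ell\in\mc{L}_F$, every irreducible polarized $U\subset\rho_\lambda$ is the member at $\lambda$ of a compatible system over $F$.
\end{theorem}
\begin{proof}
By \cite[Theorem 5.5.1]{BLGGT14}, a regular algebraic, polarized, totally odd pair $(U,\mu)$ has $U$ in a compatible system under the following conditions: $\ell\geq2(\dim U+1)$ and $\zeta_\ell\notin F$; $U$ is potentially diagonalizable above $\ell$; and $\overline{U}|_{G_{F(\zeta_\ell)}}$ is irreducible. Lemma \ref{lem:odd} gives oddness. A large $\ell$ is unramified in $F$, and $U$ is then crystalline with Hodge--Tate weights in an interval of length $\ell-2$. This implies potential diagonalizability \cite[Lemma 1.4.3]{BLGGT14}. The last condition holds for all irreducible subrepresentations of a regular system above a set of primes of density $1$ \cite[Proposition 5.3.2]{BLGGT14}.
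\end{proof}

\subsection{Formal characters}

Any torus in $\GL_n$ over $\Qlbar$ is conjugate to a diagonal one, and diagonal tori are defined over $\Q$. We may therefore compare conjugacy classes of tori for different $\ell$.

\begin{theorem}[Serre, Hui, Sen]\label{thm:formal}
Let $(\rho_\lambda)_\lambda$ be a compatible system of rank $n$ over $K$.
\begin{enumerate}
\item There is a finite extension $E/K$ such that the monodromy group $G_\lambda$ of $\rho_\lambda|_{G_E}$ is connected for all $\lambda$.
\item If $\widetilde T$ is a maximal torus of $G_\lambda$, the $\GL_n$-conjugacy class of the pair $\widetilde T\cap G_\lambda^{\mathrm{der}}\subset\widetilde T$ is independent of $\lambda$.
\item If the system is regular, then $\widetilde T$ has $n$ distinct weights.
\end{enumerate}
\end{theorem}

For (1) and (2) see \cite[Theorem 2.4, Remark 2.5]{Hui23}, and for (3) see the proof of \cite[Lemma 5.3.1]{BLGGT14}. We always take $E$ Galois over $\Q$.

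We also need Serre's argument itself. Let $\ch$ send an element of $\prod_i\GL_{n_i}$ to its tuple of characteristic polynomials.

\begin{lemma}\label{lem:serre}
Let $T,T'$ be diagonal tori in $\prod_i\GL_{n_i}$, and let $A$ be a set of tuples of polynomials over $\Qbar$. Suppose that $\lambda(A)$ and $\lambda'(A)$ have Zariski closures $\ch(T)$ and $\ch(T')$. Then $T$ and $T'$ differ by a permutation in $\prod_iS_{n_i}$.

In particular, for finitely many compatible systems of ranks $n_i$, a maximal torus of the monodromy group of their direct sum is independent of $\lambda$ up to $\prod_iS_{n_i}$.
\end{lemma}
\begin{proof}
On the full diagonal torus, $\ch$ is the quotient by $\prod_iS_{n_i}$. Over $\Qbar$, both $\ch(T)$ and $\ch(T')$ are the closure of $A$. The irreducible components of its preimage are the translates of $T$, and also those of $T'$. For the last claim, pass to a field over which the monodromy groups are connected, and take for $A$ the Frobenius polynomials away from $\ell\ell'$.
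\end{proof}

\subsection{Representations with distinct weights}

\begin{theorem}[{\cite[\S4.6]{Howe95}}]\label{thm:howe}
The non-trivial irreducible representations of simple Lie algebras whose weight spaces are all one-dimensional are:
\begin{enumerate}
\item for $\mf{sl}_{k+1}$, the symmetric and exterior powers of $\Std$ and $\Std^\vee$;
\item the standard representations of $\mf{so}_m$ and $\mf{sp}_{2m}$;
\item the spin representation of $\mf{so}_{2m+1}$ and the half-spin representations of $\mf{so}_{2m+2}$, of dimension $2^m$;
\item the two $27$-dimensional representations of $\mf{e}_6$;
\item one representation of each of $\mf{g}_2$, $\mf{sp}_6$ and $\mf{e}_7$, of dimensions $7$, $14$ and $56$.
\end{enumerate}
\end{theorem}

\section{Reduction to a strongly irreducible member}\label{sec:reduction}

Let $N/\Q$ be finite and Galois. We call $\ell$ a \emph{conjugation prime} for $N$ if it is unramified in $N$ and its Frobenius class is that of complex conjugation.

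\begin{proposition}\label{prop:induced}
Let $(\rho_\lambda)_\lambda$ be admissible over $F$, with at least one irreducible member. For any $N$, there are infinitely many conjugation primes $\ell$ for $N$ with the following property. For each $\lambda\mid\ell$ there are a CM extension $F_1/F$ and an admissible system $(r_{\lambda'})_{\lambda'}$ over $F_1$ such that $r_\lambda$ is strongly irreducible and
\[
\rho_{\lambda'}\cong\Ind_{G_{F_1}}^{G_F}r_{\lambda'}\quad\text{for all }\lambda'.
\]
In particular, if some member of the system is strongly irreducible, then $F_1=F$ and $\rho_\lambda$ is strongly irreducible for all $\lambda\mid\ell$.
\end{proposition}
\begin{proof}
Take $E$ as in Theorem \ref{thm:formal}. By part (3) of that theorem and Chebotarev, there is a prime $v$ of $E$ whose Frobenius polynomial $Q_v$ has distinct roots. Enlarge $N$ to contain $E$, $M$ and these roots. Let $\ell$ be a conjugation prime for $N$, not below $v$, which lies in $\mc{L}_K$ for every CM field $K$ between $F$ and $E$. Such primes have positive density. Given $\lambda\mid\ell$, choose $\sigma\in\Gal(\Qlbar/\Q_\ell)$ and a complex conjugation $c_0$ with $\sigma\lambda=\lambda c_0$ on $N$.

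By purity, ${}^\sigma\rho_\lambda\cong\rho_\lambda^\vee\otimes\epsilon^{-w}$. Let $U$ be a subrepresentation of $\rho_\lambda|_{G_E}$. Then ${}^\sigma U$ and $U^\vee\otimes\epsilon^{-w}$ are summands of ${}^\sigma\rho_\lambda|_{G_E}$ on which $\Frob_v$ has the same eigenvalues. Since $Q_v$ has distinct roots, they coincide.

Let $c=\gamma^{-1}c_0\gamma$ be any complex conjugation, and put $j=\lambda\gamma|_E$, so that $\sigma j=jc$. By \eqref{eq:HT},
\[
\HT_j(U^c)=\HT_{\sigma j}(U)=w-\HT_j(U).
\]
The case $U=\rho_\lambda$ shows that $\HT_j(\mu_\lambda)=\{w\}$. So the summands $U^c$ and $U^\vee\otimes\mu_\lambda$ of $\rho_\lambda^c|_{G_E}$ have the same $j$-Hodge--Tate weights. By regularity,
\begin{equation}\label{eq:allc}
U^c\cong U^\vee\otimes\mu_\lambda\quad\text{for every complex conjugation }c.
\end{equation}

The group $G_F$ permutes the irreducible summands $U_i$ of $\rho_\lambda|_{G_E}$. Let $G_{F_i}$ be the stabilizer of $U_i$. By \eqref{eq:allc} it contains every product of two complex conjugations, so $F_i$ is CM. Also by \eqref{eq:allc}, the isomorphism $\rho_\lambda^c\cong\rho_\lambda^\vee\otimes\mu_\lambda$ carries $U_i^c$ onto $U_i^\vee\otimes\mu_\lambda$. Hence $U_i$ is a polarized, strongly irreducible subrepresentation of $\rho_\lambda|_{G_{F_i}}$. By Theorem \ref{thm:extend} it lies in a compatible system over $F_i$.

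Now $\rho_\lambda$ is the sum of the inductions of the $U_i$, taking one from each $G_F$-orbit. By Chebotarev, every $\rho_{\lambda'}$ has the corresponding decomposition. One of them is irreducible, so there is only one orbit. Let $(r_{\lambda'})_{\lambda'}$ be the system containing $U_1$. Since $r_{\lambda'}\subset\rho_{\lambda'}|_{G_{F_1}}$, it is regular and pure. Each $r_{\lambda'}$ is polarized by Chebotarev, so the system is admissible by Lemma \ref{lem:odd}.
\end{proof}

The rest of the paper is devoted to the next statement.

\begin{theorem}\label{thm:reduced}
Let $(\rho_\lambda)_\lambda$ be admissible of rank $n$, where $7\nmid n$ and $16\nmid n$. Suppose that some $\rho_{\lambda_0}$ is strongly irreducible. Then $\rho_\lambda$ is irreducible for all $\lambda$ above a set of primes of Dirichlet density $1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:reduced}]
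If $F$ is totally real, replace it by its compositum with an imaginary quadratic field not contained in $E$. This changes none of the monodromy groups. By Theorem \ref{thm:aut} and Proposition \ref{prop:induced}, we may write $\rho_\lambda\cong\Ind_{G_{F_1}}^{G_F}r_\lambda$, where $(r_\lambda)_\lambda$ is admissible and has a strongly irreducible member. Its rank divides $n$, so Theorem \ref{thm:reduced} applies to it.

Suppose that $r_\lambda$ is irreducible. By regularity, a non-zero subrepresentation of $\rho_\lambda$ is the sum of its intersections with the $G_F$-translates of $r_\lambda$. It therefore meets $r_\lambda$, hence contains $r_\lambda$, and so equals $\rho_\lambda$.
\end{proof}

\section{Vertices of the weight polytope}\label{sec:polytope}

From now on we work under the hypotheses of Theorem \ref{thm:reduced}. Choose $E$ as in Theorem \ref{thm:formal} for the system $(\bigoplus_{\tau\in\Gal(M/\Q)}\rho_{\lambda\tau})_\lambda$. Let $G_\lambda$ be the monodromy group of $\rho_\lambda|_{G_E}$, and let $H_\lambda$ be its derived group.

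By Schur's lemma, $G_{\lambda_0}\subset\mathbb{G}_m\cdot H_{\lambda_0}$. Theorem \ref{thm:formal} then shows that $G_\lambda\subset\mathbb{G}_m\cdot H_\lambda$ for every $\lambda$, and that a maximal torus $T$ of $H_\lambda$ has $n$ distinct weights. Let $\Omega\subset X=X^*(T)\otimes\mathbb{R}$ be the set of these weights, and let $P$ be its convex hull. Let $\Gamma$ be the finite group of linear automorphisms of $X$ preserving $\Omega$, and fix a $\Gamma$-invariant inner product.

We identify the pairs $(X,\Omega)$ for different $\lambda$ by Theorem \ref{thm:formal}(2); the identification is well defined up to $\Gamma$. The Weyl group $W_\lambda$ of $H_\lambda$ becomes a subgroup of $\Gamma$. It is generated by reflections and fixes no non-zero vector.

\subsection{A criterion for irreducibility}

\begin{proposition}\label{prop:vertex}
Let $\lambda\mid\ell\in\mc{L}_F$, and let $U\subset\rho_\lambda$ be irreducible and polarized. If some vertex of $P$ is a weight of $U$, then $U=\rho_\lambda$.
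\end{proposition}
\begin{proof}
By Theorem \ref{thm:extend}, $U=u_\lambda$ for a compatible system $(u_{\lambda'})_{\lambda'}$. Consider a maximal torus of the monodromy group of $\rho_\lambda\oplus u_\lambda$. Each of its weights on $u_\lambda$ is a weight on $\rho_\lambda$, and one of them is a vertex of the convex hull of the weights on $\rho_\lambda$. By Lemma \ref{lem:serre}, the same holds at $\lambda_0$. Call that vertex $\nu$.

Let $G$ be the identity component of the monodromy group of $\rho_{\lambda_0}\oplus u_{\lambda_0}$. It acts irreducibly on $\rho_{\lambda_0}$, with highest weight $\nu$ for a suitable Borel subgroup. The representation $u_{\lambda_0}$ has the weight $\nu$ and no higher weight. It therefore contains the irreducible representation of $G$ of highest weight $\nu$. Thus $\dim U\geq n$.
\end{proof}

\subsection{The action of complex conjugation}

Fix a complex conjugation $c$ and, for each $\lambda$, a pairing \eqref{eq:pairing} on $\rho_\lambda$.

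\begin{proposition}\label{prop:theta}
For each $\lambda$, and a suitable choice of $T\subset H_\lambda$, there are $\theta\in\Gamma$ with $\theta^2=1$ and a linear form $x$ on $X$ such that:
\begin{enumerate}
\item for each $\omega\in\Omega$, the weight spaces of $\omega$ and $\theta\omega$ pair non-trivially;
\item $x\circ\theta=-x$, and $x$ attains its maximum on $P$ at a single point.
\end{enumerate}
\end{proposition}
\begin{proof}
Define an involution $\iota$ of $\GL_n$ by $\langle he,\iota(h)e'\rangle=\langle e,e'\rangle$. Then $\rho_\lambda(cgc)=\mu_\lambda(g)\iota(\rho_\lambda(g))$. So $\iota$ preserves $\mathbb{G}_m\cdot G_\lambda$ and its derived group $H_\lambda$. By \cite[Theorem 7.5]{St68}, it preserves a Borel subgroup of $H_\lambda$ and a maximal torus $T$ of that subgroup. Put $\theta\omega=-\omega\circ\iota$. Then (1) holds, because the pairing is non-degenerate.

Let $S_\lambda=(T^\iota)^\circ$. The sum of the positive coroots is a cocharacter of $S_\lambda$, so no root is trivial on $S_\lambda$. We claim that the $\GL_n$-conjugacy class of $S_\lambda$ is independent of $\lambda$.

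Consider the map $H_\lambda\times S_\lambda\to H_\lambda$ given by $(k,s)\mapsto ks\iota(k)^{-1}$. Its differential at $(1,s)$ is $(Y,Z)\mapsto(\Ad(s)^{-1}-\iota)Y+Z$. The image contains $(1-\iota)\Lie T+\Lie S_\lambda=\Lie T$. For general $s$ it also contains every root space, because
\[
(\Ad(s)^{-1}-\iota)(\Ad(s)^{-1}+\iota)=\Ad(s)^{-2}-1.
\]
So the map is dominant. If $h=ks\iota(k)^{-1}$, then $h\iota(h)=ks^2k^{-1}$. Moreover $h\iota(h)$ is unchanged when $h$ is multiplied by a scalar. It follows that $\ch(S_\lambda)$ is the Zariski closure of $\{\ch(h\iota(h)):h\in G_\lambda\}$.

For $h=\rho_\lambda(g)$ with $g\in G_E$, we have
\[
h\iota(h)=-\mu_\lambda(gc)^{-1}\rho_\lambda\big((gc)^2\big).
\]
If $gc$ is a Frobenius element of $F^+$, then $(gc)^2$ is one of $F$. Apart from finitely many primes, the characteristic polynomial of the right side is then independent of $\lambda$. By Chebotarev, the corresponding $h$ are dense in $G_\lambda$. The claim now follows from Lemma \ref{lem:serre}.

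The group $H_{\lambda_0}$ acts irreducibly, so the sum of its positive coroots is larger on the highest weight than on any other weight. By the claim, $S_\lambda$ also has a cocharacter $x$ whose largest weight on $\Qlbar^n$ occurs only once. Since $\iota$ fixes $x$, we have $x\circ\theta=-x$.
\end{proof}

\subsection{The shape of the polytope}

As a representation of $\Lie H_{\lambda_0}$, the space of $\rho_{\lambda_0}$ is an external product of irreducible representations $V_i$ of simple Lie algebras. Accordingly $X=\bigoplus X_i$ is an orthogonal sum, $\Omega=\prod\Omega_i$ and $P=\prod P_i$. Each $V_i$ has distinct weights, and its dimension is divisible by neither $7$ nor $16$. By Theorem \ref{thm:howe}, each $P_i$ is one of the following.
\begin{enumerate}
\item[(a)] A simplex of dimension at least $2$, or the weight polytope of an exterior power of $\Std$ for $\mf{sl}_{k+1}$ with $k\geq4$.
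\item[(b)] A cross-polytope, with vertices $\pm e_1,\dots,\pm e_m$ and $m\geq3$. This includes $\Lambda^2\Std$ for $\mf{sl}_4$ and, by triality, the half-spin representations of $\mf{so}_8$.
\item[(c)] The polytope with $27$ vertices attached to $\mf{e}_6$.
\item[(d)] A cube of dimension $1$, $2$ or $3$. Here $V_i$ is the spin representation of $\mf{so}_3$, $\mf{so}_5$ or $\mf{so}_7$, or $\Sym^a\Std$ for $\mf{sl}_2$ with $a\geq2$, or the standard representation of $\mf{so}_5$.
\end{enumerate}
Let $X_\square$ be the sum of the $X_i$ of kind (d). Choose coordinates on it in which the product of the cubes is $[-1,1]^r$.

Every edge of $P$ is a translate of an edge of some $P_i$. The edge directions of $P_i$ are those of all the roots in kinds (a) and (c), and those of the $e_a\pm e_b$ in kind (b). In these three kinds they cannot be divided into two mutually orthogonal non-empty sets. In kind (d) they are pairwise orthogonal. Since $\Gamma$ permutes the edges of $P$, it follows that $\Gamma$ permutes the $X_i$ of each of the kinds (a), (b), (c), and acts on $X_\square$ by signed permutations of the coordinates.

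A reflection in $\Gamma$ fixes a non-zero vector in each $X_i$ of kind (a), (b) or (c), since these have dimension at least $2$. It therefore preserves each of them, as well as $X_\square$, and it acts non-trivially on only one of these spaces. Thus for every $\lambda$ we have
\begin{equation}\label{eq:product}
W_\lambda=W_\square\times\prod_{i\text{ not of kind (d)}}W_i,
\end{equation}
where each factor is a reflection group on the corresponding space, with no non-zero fixed vector.

Call a coordinate on $X_\square$ a \emph{spin coordinate} if it takes only the values $\pm1$ on $\Omega$. These are the coordinates belonging to the spin representations in (d), and $\Gamma$ permutes them up to sign. Each contributes a factor $2$ to $n$, so there are at most three.

\begin{definition}\label{def:exceptional}
If there are three spin coordinates, let $\pm\alpha_1,\pm\alpha_2,\pm\alpha_3$ be the edge vectors of $P$ in their directions. In this case we call $\lambda$ \emph{exceptional} if $\Lie H_\lambda$ has a simple factor $\mf{so}_6$ whose standard representation has the weights $\pm\alpha_1,\pm\alpha_2,\pm\alpha_3$. If there are fewer spin coordinates, as happens when $8\nmid n$, then no $\lambda$ is exceptional.
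\end{definition}

\begin{lemma}\label{lem:cube}
If $\lambda$ is not exceptional, then $-1\in W_\square$.
\end{lemma}
\begin{proof}
A reflection group of signed permutations with no non-zero fixed vector is a product of groups of types $B_k$ $(k\geq1)$ and $D_k$ $(k\geq2)$, acting on disjoint sets of coordinates. Suppose that $-1\notin W_\square$. Then some factor has type $D_k$ with $k\geq3$ odd. It comes from a simple factor $\mf{so}_{2k}$ of $\Lie H_\lambda$. The weights of this factor form the projection $\Omega'\subset[-1,1]^k$ of $\Omega$ to the $k$ coordinates in question.

We claim that $\Omega'$ contains no interior point of an edge of $[-1,1]^k$. Each irreducible $\mf{so}_{2k}$-constituent of $\rho_\lambda$ has distinct weights. By Theorem \ref{thm:howe}, its extremal weights are $0$, or the vectors $\pm se_a$, or the vectors $(\pm s,\dots,\pm s)$ with a fixed parity of minus signs, for some $s>0$. (For $k=3$, the last case includes the symmetric powers for $\mf{sl}_4$.) At most one of these lies on a given edge of the cube, and it is then an endpoint. Any weight of the constituent on that edge is a convex combination of its extremal weights on that edge. This proves the claim.

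As $k$ is odd, some $V_i$ contributes an odd number of the $k$ coordinates. If $V_i$ were not a spin representation, it would contribute exactly one, and this coordinate would take a value in $(-1,1)$ on $\Omega_i$. Choosing vertices in all the other factors would contradict the claim. So one of the $k$ coordinates is a spin coordinate. All of them are, since $D_k$ permutes them transitively. Hence $k=3$ and $\Omega'=\{\pm1\}^3$. Thus $\mf{so}_6$ acts through its half-spin representations, and its standard representation has the weights $\pm2e_a=\pm\alpha_a$. So $\lambda$ is exceptional.
\end{proof}

\subsection{Irreducibility away from the exceptional places}

\begin{proposition}\label{prop:orbit}
If $\lambda\mid\ell\in\mc{L}_F$ is not exceptional, then $\rho_\lambda$ is irreducible.
\end{proposition}
\begin{proof}
Take $\theta$ and $x$ from Proposition \ref{prop:theta}, and let $\omega^+$ be the vertex of $P$ at which $x$ is largest. Then $\omega^-=\theta\omega^+$ is the unique point of $P$ at which $x$ is smallest. Their components $\omega_i^\pm$ have the same properties in $P_i$. In particular, $\omega_i^-=-\omega_i^+$ whenever $P_i=-P_i$.

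We show that, outside kind (c), the factors in \eqref{eq:product} carry the components of $\omega^+$ to those of $\omega^-$. On $X_\square$ this is Lemma \ref{lem:cube}. On the other $X_i$, every $W_i$-orbit has sum zero. So an orbit of vertices of a cross-polytope is stable under $-1$, and an orbit of vertices of a simplex contains all the vertices.

There remain the exterior powers for $\mf{sl}_{k+1}$ with $k\geq4$. Here $W_i$ permutes the edge directions, so it lies in the automorphism group $S_{k+1}\times\{\pm1\}$ of the root system $A_k$. An element of $-S_{k+1}$ has trace at most $1$, whereas a reflection has trace $k-2\geq2$. So $W_i$ is generated by transpositions. Having no fixed vector, it equals $S_{k+1}$, which is transitive on the vertices.

Finally, the product of the $P_i$ of kind (c) has an odd number of vertices, so $\theta$ fixes one of them. Substitute it for the corresponding components of $\omega^+$. We obtain a vertex $\nu$ of $P$ with $\theta\nu\in W_\lambda\nu$.

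Let $U\subset\rho_\lambda$ be the irreducible $G_F$-subrepresentation having $\nu$ as a weight. It also has the weight $\theta\nu$, so the pairing is non-zero on $U$. As $U$ is irreducible, the pairing is non-degenerate on $U$, and $U$ is polarized. By Proposition \ref{prop:vertex}, $U=\rho_\lambda$.
\end{proof}

\section{The exceptional places}\label{sec:exceptional}

It remains to show that the primes below exceptional $\lambda$ have density zero. We may assume that there are three spin coordinates.

\subsection{A discriminant}

The $\alpha_a$ are differences of weights. We may therefore view them as characters of the maximal torus $\widetilde T$ of $G_\lambda$, which we take to be diagonal and independent of $\lambda$. The function
\[
d=\prod_{a=1}^3(\alpha_a-\alpha_a^{-1})^2
\]
on $\widetilde T$ is defined over $\Q$. It is invariant under the stabilizer of $\widetilde T$ in $S_n$, because $\Gamma$ permutes the $\pm\alpha_a$.

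Call a prime $v$ of $E$ \emph{generic} if $Q_v=\ch(t)$ for a point $t\in\widetilde T(\Qbar)$ which has $d(t)\neq0$ and lies in no other $S_n$-translate of $\widetilde T$. This is a non-empty Zariski open condition on $\Frob_v$, so generic Frobenius elements are dense in the Galois images considered below. The number $d_v=d(t)$ depends only on $Q_v$, compatibly with Galois conjugation, and so lies in $M^\times$. By purity, every conjugate of $\alpha_a(t)$ has absolute value $1$. Hence $d_v$ is totally real and totally negative.

For a non-empty subset $J\subset\Gal(M/\Q)$, put
\[
d_{J,v}=\prod_{\tau\in J}\tau(d_v),\qquad
L_J=\Q\Big(\sqrt{d_{J,v}/d_{J,v'}}\ :\ v,v'\text{ generic}\Big).
\]
The field $L_J$ is totally real.

Given $\lambda\mid\ell$, realize all the $\rho_{\lambda\tau}$, for $\tau\in\Gal(M/\Q)$, over a finite extension $\Lambda/\Q_\ell$. Let $\mc{G}$ be the Zariski closure of the image of $G_E$ in the $\Q_\ell$-group $\prod_\tau\Res_{\Lambda/\Q_\ell}\GL_n$. Each ${}^\sigma\rho_{\lambda\tau}$ is isomorphic to some $\rho_{\lambda\tau'}$. So over $\Qlbar$ the group $\mc{G}$ is the monodromy group of $\bigoplus_\tau\rho_{\lambda\tau}|_{G_E}$, which is connected and reductive.

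Pulling back from the quotient $G_{\lambda\tau}$ gives characters $\pm\alpha_{a,\tau}$ of any maximal torus of $\mc{G}$. Call $J$ \emph{independent} if the $3|J|$ characters $\alpha_{a,\tau}$ with $\tau\in J$ are linearly independent. By Lemma \ref{lem:serre}, this condition does not depend on $\lambda$. Put
\[
\delta_J=\prod_{\tau\in J}\prod_{a=1}^3(\alpha_{a,\tau}-\alpha_{a,\tau}^{-1}).
\]
Its square is Weyl invariant, and so extends to a regular class function $d_J$ on $\mc{G}_{\Qlbar}$. For generic $v\nmid\ell$ we have $d_J(\Frob_v)=\lambda(d_{J,v})$.

\begin{lemma}\label{lem:square}
If $\lambda\mid\ell$ is exceptional, there is an independent $J$ such that $\lambda(d_{J,v}/d_{J,v'})\in(\Q_\ell^\times)^2$ for all generic $v,v'\nmid\ell$.
\end{lemma}
\begin{proof}
Regard the factor $\mf{s}\cong\mf{so}_6$ of Definition \ref{def:exceptional} as a simple factor of $\Lie\mc{G}_{\Qlbar}$. Suppose that $\sigma\in\Gal(\Qlbar/\Q_\ell)$ satisfies $\sigma\lambda=\lambda\tau$ on $M$. Then the standard representation of the factor $\sigma(\mf{s})$ has the weights $\pm\alpha_{a,\tau}$. Form $J$ by choosing one such $\tau$ for each distinct conjugate of $\mf{s}$. Then $J$ is independent. The function $d_J$ is determined by the Galois-stable set of these factors, so it is defined over $\Q_\ell$.

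The Weyl group of $\mf{so}_6$ changes an even number of signs. So $\delta_J$ itself is Weyl invariant, and extends to a regular class function with square $d_J$. Since $\mc{G}$ is geometrically irreducible, each $\sigma$ sends this function to $\pm\delta_J$. Hence $\delta_J(\Frob_v)/\delta_J(\Frob_{v'})$ lies in $\Q_\ell$.
\end{proof}

\begin{lemma}\label{lem:infinite}
If $J$ is independent, then $L_J$ has infinite degree over $\Q$.
\end{lemma}
\begin{proof}
Suppose that $L_J$ is a number field. By Chebotarev, there is a prime $v_0$ of $E$ such that $\Frob_{v_0}$ has as many distinct eigenvalues on $\bigoplus_\tau\rho_{\lambda\tau}\otimes\rho_{\lambda\tau}^\vee$ as this representation has distinct weights. Neither number depends on $\lambda$, as long as $v_0\nmid\ell$. Let $N$ be a Galois number field containing $L_J$ and the roots of $Q_{v_0}$. By Proposition \ref{prop:induced}, we can choose a conjugation prime $\ell$ for $N$, not below $v_0$, above which all members of the system are strongly irreducible. Fix $\lambda\mid\ell$.

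Since $L_J$ is totally real, $\lambda(L_J)\subset\Q_\ell$. By continuity,
\begin{equation}\label{eq:squares}
d_J(g)/d_J(g')\in(\Q_\ell^\times)^2
\end{equation}
for all $g,g'$ in the image of $G_E$ at which $d_J$ is non-zero. This image contains a neighbourhood of $1$ in $\mc{G}^{\mathrm{der}}(\Q_\ell)$. Indeed, its Lie algebra has algebraic hull $\Lie\mc{G}$, and so contains the derived algebra of $\Lie\mc{G}$ \cite[Corollary 7.9]{Bor91}. We shall contradict \eqref{eq:squares} by moving inside a subgroup of rank one.

By the choice of $v_0$, the element $g_0=\Frob_{v_0}$ of $\mc{G}(\Q_\ell)$ is regular semisimple. It lies in a unique maximal torus $\mc{T}$, which is defined over $\Q_\ell$, and distinct roots take distinct values at $g_0$. Each such value is the image under $\lambda$ of a quotient of two roots of some $\tau(Q_{v_0})$. By purity and the choice of $\ell$, each element of $\Gal(\Qlbar/\Q_\ell)$ fixes or inverts this value. It therefore sends every root $\alpha$ of $\mc{T}$ to $\pm\alpha$.

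Each $\alpha_{a,\tau}$ is a root. Indeed, $H_{\lambda\tau}$ acts irreducibly, so the weights on an edge of $P$ form a root string, and an edge in a spin direction contains just two weights. Among the $\alpha_{a,\tau}$ with $\tau\in J$, fix one and call it $\alpha$; let $\beta$ run over the others. The reflection in $\alpha$ permutes these $3|J|$ characters up to sign. As they are linearly independent, this forces $\langle\beta,\alpha^\vee\rangle=0$ for every $\beta$.

The subgroup $\mc{K}$ generated by the root groups of $\pm\alpha$ is defined over $\Q_\ell$. Its Lie algebra is the space of trace zero elements of a possibly split quaternion algebra over $\Q_\ell$. Choose a small $Z\in\Lie(\mc{T}\cap\mc{G}^{\mathrm{der}})$, defined over $\Q_\ell$, with $\alpha(Z)=0$ and all $\beta(Z)\neq0$. For small $Y\in\Lie\mc{K}$ with $y=Y^2\in\Q_\ell^\times$, the element $g_Y=\exp(Z)\exp(Y)$ lies in the image of $G_E$. It is conjugate under $\mc{K}(\Qlbar)$ to $\exp(Z)\,\alpha^\vee(\exp\sqrt y)$. Therefore
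\[
d_J(g_Y)=C\big(\exp(2\sqrt y)-\exp(-2\sqrt y)\big)^2\in Cy\,(\Q_\ell^\times)^2,
\]
where $C\neq0$ does not depend on $Y$. By \eqref{eq:squares} and scaling, the non-degenerate ternary quadratic form $Y\mapsto Y^2$ represents only one class in $\Q_\ell^\times/(\Q_\ell^\times)^2$. But such a form misses at most one class \cite[Chapter IV, \S2.2]{Ser73}, and there are at least four.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:reduced}]
There are finitely many subsets $J$. By Proposition \ref{prop:orbit}, it is therefore enough to fix an independent $J$ and to show that the set $\mc{B}$ of primes $\ell$ for which some $\lambda\mid\ell$ satisfies the conclusion of Lemma \ref{lem:square} with this $J$ has density zero.

Let $M_J\subset M$ be the field generated by all the ratios $d_{J,v}/d_{J,v'}$. Choose finitely many ratios which generate $M_J$, and let $L$ be the field generated by their square roots. Then $L/M_J$ is Galois, and by Lemma \ref{lem:infinite} we can make its degree as large as we like. For all but finitely many $\ell\in\mc{B}$, the field $L$ embeds in $\Q_\ell$. So some prime of $M_J$ of norm $\ell$ splits completely in $L$. By Chebotarev, $\mc{B}$ has upper Dirichlet density at most $1/[L:M_J]$, and hence has density zero.
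\end{proof}

\begin{thebibliography}{BLGGT14}

\bibitem[BLGGT14]{BLGGT14}
T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor,
\emph{Potential automorphy and change of weight},
Ann. of Math. (2) \textbf{179} (2014), 501--609.

\bibitem[Bor91]{Bor91}
A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Graduate Texts in Mathematics 126, Springer, 1991.

\bibitem[Dai26]{Dai26}
B.~Dai, \emph{Irreducibility of polarized automorphic Galois representations of type $G_2$}, arXiv:2611.39157.

\bibitem[FW25]{FW25}
Z.~Feng and D.~Whitmore,
\emph{Irreducibility of polarized automorphic Galois representations in infinitely many dimensions}, arXiv:2507.22631.

\bibitem[How95]{Howe95}
R.~Howe, \emph{Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond},
The Schur lectures (1992), Israel Math. Conf. Proc. 8, 1995, 1--182.

\bibitem[Hui23]{Hui23}
C.-Y.~Hui, \emph{Monodromy of subrepresentations and irreducibility of low degree automorphic Galois representations},
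J. Lond. Math. Soc. (2) \textbf{108} (2023), 2436--2490.

\bibitem[HY26]{HY26}
C.-Y.~Hui and J.~Yu, \emph{Determining representations from type A irreducible formal characters}, arXiv:2612.07125.

\bibitem[Lee26]{Lee26}
W.~Lee, \emph{On algebraic monodromy groups of odd spin and half-spin representations}, arXiv:2612.35208.

\bibitem[LP90]{LP90}
M.~Larsen and R.~Pink, \emph{Determining representations from invariant dimensions},
Invent. Math. \textbf{102} (1990), 377--398.

\bibitem[LP92]{LP92}
M.~Larsen and R.~Pink, \emph{On $\ell$-independence of algebraic monodromy groups in compatible systems of representations},
Invent. Math. \textbf{107} (1992), 603--636.

\bibitem[PT15]{PT15}
S.~Patrikis and R.~Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations},
Compos. Math. \textbf{151} (2015), 207--229.

\bibitem[Ser73]{Ser73}
J.-P.~Serre, \emph{A course in arithmetic}, Graduate Texts in Mathematics 7, Springer, 1973.

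\bibitem[Ste68]{St68}
R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80, 1968.

\bibitem[Xia19]{Xia19}
Y.~Xia, \emph{Irreducibility of automorphic Galois representations of low dimensions},
Math. Ann. \textbf{374} (2019), 1953--1986.

\end{thebibliography}

\end{document}
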